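\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\wx}{\widehat{x}}
\newcommand{\wn}{\widehat{\nabla}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title{A logarithmic epiperimetric inequality at isolated singularities\\ of the lower dimensional obstacle problem}
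\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a logarithmic epiperimetric inequality for the lower dimensional obstacle problem near every homogeneous solution with an isolated singularity. It holds in every dimension, for every fractional order $s$ and at every frequency, with no integrability assumption, and it implies that a blow-up of this kind is unique. The logarithm cannot be removed. In dimension $n\geq4$ and at each frequency $2m-1+s$, $m\geq2$, we find the optimal exponent near generic half-space solutions, and we construct solutions which approach their blow-up exactly at the rate $|\log r|^{-1/2}$.
\end{abstract}

\section*{Introduction}

In the lower dimensional obstacle problem a membrane has to stay above an obstacle carried by a hyperplane. For the Dirichlet energy this is the scalar Signorini problem. For its weighted versions it is the local form of the obstacle problem for the fractional Laplacian $(-\Delta)^s$, see \cite{CS,CSS}.

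Let $n\geq3$, $s\in(0,1)$, $a:=1-2s$ and $d\mu_a:=|x_n|^a dx$. We write $x=(\wx,x_n)$, we call $\{x_n=0\}$ the thin space, and all functions are even in $x_n$. By a \emph{solution} we mean a minimizer of $\int_{B_1}|\nabla v|^2d\mu_a$ in a class
\[
\mathfrak A_c:=\{v\in H^1(B_1,\mu_a)\,:\,v\geq0\text{ on }B_1',\ v=c\text{ on }\partial B_1\},\qquad B_1':=B_1\cap\{x_n=0\}.
\]
Set $L_a:=\operatorname{div}(|x_n|^a\nabla\,\cdot\,)$ and $g_u:=-2\lim_{x_n\downarrow0}x_n^a\partial_nu$. The Euler--Lagrange conditions are
\[
-L_au=g_u\,\mathcal H^{n-1}\llcorner B_1',\qquad u\geq0,\quad g_u\geq0,\quad u\,g_u=0\quad\text{on }B_1'.
\]
The contact set is $\Lambda(u):=B_1'\cap\{u=0\}$, and the free boundary $\Gamma(u)$ is its boundary in $B_1'$.

At a point $x_0\in\Lambda(u)$ the frequency function
\[
N^{x_0}(r,u):=\frac{r\int_{B_r(x_0)}|\nabla u|^2d\mu_a}{\int_{\partial B_r(x_0)}u^2|x_n|^ad\mathcal H^{n-1}}
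\]
decreases, as $r\downarrow0$, to a number $\lambda$, the frequency of $x_0$. The functions $u(x_0+r\,\cdot)$, normalized in $L^2(\partial B_1,|x_n|^a\mathcal H^{n-1})$, converge along subsequences to nonzero $\lambda$-homogeneous solutions in $\R^n$. Such solutions are called \emph{cones}, and these limits are the \emph{blow-ups} of $u$ at $x_0$. The basic question is whether the blow-up is unique, and how fast it is approached.

The known answers depend on the frequency. The points of $\Gamma(u)$ with the lowest frequency $1+s$ are called \emph{regular}. They were analysed in \cite{ACS,CSS}, and then through epiperimetric inequalities in the manner of Weiss \cite{Weiss} by Focardi and Spadaro \cite{FS16}, by Garofalo, Petrosyan, Pop and Smit Vega Garcia \cite{GPPS} and by Geraci \cite{Ger}. Uniqueness is known at the frequencies $2m$ by \cite{GP,GR}, with a logarithmic rate by \cite{CSV,Car}, and at the frequencies $2m+2s$ by \cite{FRS,SY1,CV24,CC}. Results valid outside an exceptional set were obtained by Focardi and Spadaro \cite{FS18} and by Franceschini and Serra \cite{FrSe}. Savin and Yu \cite{SY2} treated the half-space cones of frequency $7/2$ for $n=3$ and $s=1/2$.

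All these results use an explicit description of the cones involved. In general there is no such description: Franceschini and Savin \cite{FrSa} found cones in $\R^3$ whose frequencies do not occur in two dimensions.

\medskip
Our aim is an epiperimetric inequality that needs no classification. We say that a cone $\psi$ has an \emph{isolated singularity} if
\begin{quote}
every point of $\Gamma(\psi)\setminus\{0\}$ is regular, and $g_\psi>0$ in the relative interior of $\Lambda(\psi)\setminus\{0\}$.
\end{quote}
Nothing is assumed on the frequency, on the topology of $\Lambda(\psi)$, or on the kernel of the linearized problem. Let $S:=\partial B_1$, $d\sigma:=|x_n|^ad\mathcal H^{n-1}$, and let $\|\cdot\|$ be the norm of $L^2(S,\sigma)$. Given $\lambda$, we use the rescalings and the boundary adjusted energy
\[
u_{x_0,r}(x):=\frac{u(x_0+rx)}{r^\lambda},\qquad W(v):=\int_{B_1}|\nabla v|^2d\mu_a-\lambda\int_Sv^2d\sigma .
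\]

\begin{teo}[Epiperimetric inequality]\label{t:epi}
Let $\psi$ be a cone of degree $\lambda$ with an isolated singularity. There are $\delta,\kappa>0$ and $\gamma\in(0,1)$ with the following property. If $c\in H^1(B_1,\mu_a)$ is $\lambda$-homogeneous, $c\geq0$ on $B_1'$, $\|c-\psi\|\leq\delta$ and $|W(c)|\leq1$, then
\[
\inf_{v\in\mathfrak A_c}W(v)\leq W(c)-\kappa\,|W(c)|^{1+\gamma}.
\]
\end{teo}

\begin{teo}[Uniqueness of blow-ups]\label{t:uniq}
Let $\psi$, $\lambda$ and $\gamma$ be as in Theorem~\ref{t:epi}.
\begin{itemize}
\item[(i)] If $\psi$ is a blow-up of a solution $u$ at $x_0$, then it is the only one. There is a positive multiple $\psi_0$ of $\psi$ such that, for small $r$,
\[
\|u_{x_0,r}-\psi_0\|_{L^\infty(B_1)}\leq C|\log r|^{-\frac{1-\gamma}{2\gamma}} .
\]
Moreover all the points of $\Gamma(u)\setminus\{x_0\}$ close to $x_0$ are regular.
\item[(ii)] Every cone sufficiently close to $\psi$ in $L^2(S,\sigma)$ has degree $\lambda$. Hence the cones with an isolated singularity have at most countably many degrees.
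\end{itemize}
\end{teo}

Our third result shows that the inequality of Weiss, that is the case $\gamma=0$, fails for the simplest cones of this kind. Write $\wx=(x_1,y)$ with $y\in\R^{n-2}$. A \emph{half-space cone} is a cone whose contact set, after a rotation of the thin space, is $\{x_1\leq0,\,x_n=0\}$. If it has an isolated singularity, then its degree is $2m-1+s$ for some $m\geq1$. Its trace is then a constant times $A_1(y)(x_1)_+^{1+s}$ up to higher powers of $x_1$, where $A_1$ is a homogeneous polynomial of degree $2m-2$, positive for $y\neq0$. Every such polynomial occurs (see Section~\ref{s:half}).

\begin{teo}[Optimality]\label{t:half}
Let $n\geq4$ and $m\geq2$. Let $\psi$ be a half-space cone of degree $\lambda=2m-1+s$ with an isolated singularity, and assume that $A_1$ has no repeated factor. (This is automatic for $m=2$.)
\begin{itemize}
\item[(i)] Every cone sufficiently close to $\psi$ is a half-space cone.
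\item[(ii)] Theorem~\ref{t:epi} holds with $\gamma=1/2$, and with no smaller exponent.
\item[(iii)] There are half-space cones $\psi_0$ arbitrarily close to $\psi$, and solutions $u$, such that for small $r$
\[
C^{-1}|\log r|^{-1/2}\leq\|u_{0,r}-\psi_0\|\leq C|\log r|^{-1/2}.
\]
\end{itemize}
\end{teo}

Theorem~\ref{t:uniq} is the counterpart of Simon's theorem \cite{Simon} on minimal cones with an isolated singularity. For the one-phase problem this was proved by Engelstein, Spolaor and Velichkov \cite{ESV} and, for non-minimizing solutions, by Carducci and Velichkov \cite{CV26}. Theorem~\ref{t:half} should be compared with \cite{SY2}, where half-space cones with an isolated singularity in $\R^3$ are approached at a power rate. From dimension four on they are not integrable, and solutions as slow as those of Adams and Simon \cite{AS} appear. To our knowledge these are the first examples of slow convergence at a frequency other than $2m$.

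We do not treat cones with a non-regular ray, such as the degenerate half-space cones included in \cite{SY2}. Thus we do not obtain uniqueness at every free boundary point. For an arbitrary cone our argument only reduces the problem to a \L ojasiewicz inequality for one function $V$ of finitely many variables.

\medskip
The function $V$ is a Moreau-type envelope of the energy on the sphere. A \L ojasiewicz inequality for $V$ gives the epiperimetric inequality in a few lines. The link between the two kinds of inequality for constrained problems is due to Colombo, Spolaor and Velichkov \cite{CSV2}. The main point is to prove that $V$ is real analytic, although the free boundary moves with the variables.

For this we use the implicit function theorem, with deformations that preserve the distance from the free boundary to first order. Deformations of this type appear in the theory of $\mathbb Z/2$ harmonic forms. There Donaldson \cite{Don} used the Nash--Moser theorem, and the recent preprint \cite{Def} replaces it with the implicit function theorem in Banach spaces. Our expansions at the free boundary follow the ideas of De Silva and Savin \cite{DS}.

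The paper is organized as follows. Section~\ref{s:prel} collects known facts. Section~\ref{s:red} introduces $V$, and Section~\ref{s:an} proves that it is analytic. Section~\ref{s:epi} contains the proofs of Theorems~\ref{t:epi} and~\ref{t:uniq}. In Section~\ref{s:half} we compute the quartic term of $V$ at half-space cones and prove Theorem~\ref{t:half}. The Appendix describes the homogeneous solutions in the complement of a half-hyperplane.

\section{Preliminary results}\label{s:prel}

We identify a $\lambda$-homogeneous function with its restriction to $S$. We denote by $\langle\cdot,\cdot\rangle$ the scalar product of $L^2(S,\sigma)$ and by $\wn$ the gradient in $\wx$. Set $S':=S\cap\{x_n=0\}$ and
\begin{gather*}
H:=H^1(S,\sigma),\qquad \KK:=\{c\in H: c\geq0\text{ on }S'\},\qquad \lambda_*:=\lambda(\lambda+n-2+a),\qquad\beta:=n-2+a+2\lambda,\\
Q(c,c'):=\int_S(\nabla_\theta c\cdot\nabla_\theta c'-\lambda_*cc')\,d\sigma,\qquad Q(c):=Q(c,c).
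\end{gather*}
For a thin point $y$, let $[f]_{y,\rho}$ be the square root of the $\mu_a$-average of $|f|^2$ on $B_\rho(y)$.

We start with the model problem. Let $d:=|(x_1,x_n)|$. A \emph{slit solution} is a function in $H^1_{loc}(\mu_a)$ which vanishes on $\{x_1\leq0,\,x_n=0\}$ and solves $L_az=0$ in the complement of this set. Factorials are understood in the sense of Euler's Gamma function. The next lemma is proved in the Appendix; compare \cite{DS,FS18}.

\begin{lem}\label{l:slit}
There are slit solutions $U_k(x_1,x_n)$, $k\geq0$, homogeneous of degree $s+k$, such that $U_0=(d+x_1)^s/(2^ss!)$ and $\partial_1U_{k+1}=U_k$. Their traces $f_k$ and the functions $g_k:=g_{U_k}$ are
\[
f_k(x_1)=\frac{(x_1)_+^{k+s}}{(k+s)!},\qquad g_k(x_1)=(-1)^{k+1}\kappa_s\frac{(x_1)_-^{k-s}}{(k-s)!},
\]
with $\kappa_s>0$ and $g_k=0$ for $x_1>0$. Every nonzero homogeneous slit solution in $\R^n$ has degree $s+j$ with $j\geq0$ an integer. Those of degree $s+j$ are exactly the sums
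\[
\sum_{k=0}^jZ_k[B_k],\qquad Z_k[B]:=U_k\Big(B+\sum_{i\geq1}c_{k,i}\,d^{2i}\Delta^iB\Big),
\]
where $B_k$ is any homogeneous polynomial of degree $j-k$ in $y=(x_2,\dots,x_{n-1})$ and the $c_{k,i}$ are constants.
\end{lem}

We shall use the following known results.

\begin{itemize}
\item[(K1)] \cite{CSS}, \cite[Section 1]{Ger}. For a solution $u$, the functions $u$ and $x_n^a\partial_nu$ are locally H\"older continuous in $\{x_n\geq0\}$ and $\wn u$ is locally $C^s$, with bounds depending on $\|u\|_{L^2(\mu_a)}$. If $u,v$ are solutions, then $|u-v|$ is an $L_a$-subsolution. Hence $\|(u-v)(r\,\cdot)\|$ is nondecreasing in $r$, and $u-v$ satisfies the local $L^\infty$ and Caccioppoli estimates. In particular $\wn u\in H^1_{loc}(\mu_a)$.

\item[(K2)] \cite{CS,CSS}. The frequency of a contact point is upper semicontinuous with respect to the point and to the local convergence of solutions to a nonzero limit. At a free boundary point it equals $1+s$ or is at least $2$.

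\item[(K3)] Near a regular point, $\Gamma(u)$ is a $C^\infty$ hypersurface of the thin space \cite{JN,KRS}, and $\Lambda(u)$ lies on one side of it. Let $\nu(y)$ be the unit normal pointing to the other side. There are $\alpha_0>0$ and a continuous function $\omega>0$ such that, locally uniformly in $y\in\Gamma(u)$,
\begin{equation}\label{e:reg}
|u-\omega(y)U_1|\leq C|x-y|^{1+s+\alpha_0},\qquad|\wn u-\omega(y)U_0\,\nu(y)|\leq C|x-y|^{s+\alpha_0},
\end{equation}
where $U_k$ is evaluated at $(\nu(y)\cdot(\wx-y),x_n)$. This is the power rate of \cite[Section 5]{Ger}, interpolated with (K1).

\item[(K4)] Let $x$ be a thin point, $\rho\leq1$, and let $f$ be smooth. If $-L_av=|x_n|^af$ in $B_\rho(x)$, then $|v(x)|\leq C([v]_{x,\rho}+\rho^2\|f\|_{C^2})$. If instead the equation holds off the thin space and $v$ vanishes on it, then $g_v$ is continuous and $\rho^{2s}|g_v(x)|$ satisfies the same bound. This follows from the local boundedness \cite{FKS} of $v$, $\wn v$ and $\wn^2v$, by integrating the equation in $x_n$.
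\end{itemize}

We also use the compactness of the embedding and of the traces of $H^1(\mu_a)$, recalled in \cite[Section 1]{Ger}. If a closed set $\Lambda$ is locally a Lipschitz subgraph in the thin space, then a function with zero trace on $\Lambda$ is an $H^1(\mu_a)$ limit of smooth functions vanishing near $\Lambda$. To see this, translate along the thin space and then use Hardy's inequality in $x_n$.

If $v(r\theta)=r^\lambda\tilde v(r,\theta)$, an integration by parts in $r$ gives
\begin{equation}\label{e:polar}
W(v)=\int_0^1r^{\beta-1}\big(Q(\tilde v(r))+r^2\|\partial_r\tilde v\|^2\big)\,dr .
\end{equation}
In particular $W(c)=Q(c)/\beta$ when $c$ is $\lambda$-homogeneous. For a solution $u$ in $B_1$ and $t\geq0$ we set
\[
w(t):=u_{0,e^{-t}}|_S,\qquad W(t):=W(u_{0,e^{-t}})=\big(N^0(e^{-t},u)-\lambda\big)\|w(t)\|^2 .
\]
The formulae for the derivatives of the volume and boundary energies \cite[Lemma 2.4]{Ger} give the Weiss identity
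\begin{equation}\label{e:weiss}
-W'(t)=2\|w'(t)\|^2=2\big(Q(w(t))-\beta W(t)\big)\qquad\text{for a.e. }t.
\end{equation}

\section{The reduced energy}\label{s:red}

Let $E\subset H$ be spanned by the eigenfunctions of the weighted spherical Laplacian with eigenvalue at most $\lambda_*$. This is a finite dimensional space of restrictions of polynomials \cite{CSS}. Let $\Pi$ be the orthogonal projection onto $E$ and let $K:=\lambda_*+1$. Then
\[
\|c\|_*^2:=Q(c)+K\|\Pi c\|^2
\]
defines an equivalent norm on $H$. For $p\in E$ we set
\[
\GG_p(c):=Q(c)+K\|\Pi c-p\|^2,\qquad V(p):=\min_{c\in\KK}\GG_p(c).
\]
The functional $\GG_p$ is strictly convex. Its minimizer $c_p$ is characterized by
\begin{equation}\label{e:vi}
Q(c_p,c-c_p)\geq\langle q_p,c-c_p\rangle\quad\text{for all }c\in\KK,\qquad\text{where }q_p:=K(p-\Pi c_p).
\end{equation}
It follows that $p\mapsto c_p$ is Lipschitz, that $V$ is of class $C^1$, and that
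\begin{equation}\label{e:gap}
\nabla V(p)=2q_p,\qquad\GG_p(c)\geq V(p)+\|c-c_p\|_*^2\quad\text{for all }c\in\KK .
\end{equation}
A cone $\psi$ of degree $\lambda$ satisfies \eqref{e:vi} with $q=0$. So for $p_0:=\Pi\psi$ we have $c_{p_0}=\psi$, $V(p_0)=0$ and $\nabla V(p_0)=0$.

The next two lemmas bound $W$ from above and from below in terms of $V$. They hold for every $\lambda>0$.

\begin{lem}\label{l:comp}
Let $c\in\KK$, $p:=\Pi c$ and $D:=Q(c)-V(p)$. Then, with $C$ and $\kappa_0>0$ depending only on $n,s,\lambda$,
\[
|\nabla V(p)|^2\leq CD,\qquad\inf_{\mathfrak A_c}W\leq W(c)-\kappa_0D .
\]
\end{lem}

\begin{proof}
Since $\GG_p(c)=Q(c)$, \eqref{e:gap} gives $\|c-c_p\|_*^2\leq D$. Moreover $\nabla V(p)=2K\Pi(c-c_p)$, which proves the first estimate.

For $\eps\in(0,1)$ let $\tilde v(r):=c+\eps(1-r)(c_p-c)\in\KK$. By convexity,
\[
Q(\tilde v(r))\leq\GG_p(\tilde v(r))\leq Q(c)-\eps(1-r)D .
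\]
By \eqref{e:polar}, the function $v=r^\lambda\tilde v\in\mathfrak A_c$ satisfies $W(v)\leq W(c)-\frac{\eps D}{\beta(\beta+1)}+C\eps^2D$. We conclude by fixing $\eps$ small.
\end{proof}

\begin{lem}\label{l:mean}
Let $v\in H^1(B_1,\mu_a)$ with $v\geq0$ on $B_1'$, and set $\overline v:=\beta\int_0^1r^{\beta-1-\lambda}v(r\,\cdot)\,dr\in\KK$. Then
\[
V(\Pi\overline v)\leq Q(\overline v)\leq\beta W(v).
\]
\end{lem}

\begin{proof}
The first inequality is clear. The function $\overline v$ is the mean of $\tilde v(r)$ for the probability measure $d\pi=\beta r^{\beta-1}dr$. Hardy's inequality gives
\[
\int\|\tilde v-\overline v\|^2d\pi\leq\int\|\tilde v-\tilde v(1)\|^2d\pi\leq\frac4{\beta^2}\int r^2\|\partial_r\tilde v\|^2d\pi .
\]
By \eqref{e:polar}, $\beta W(v)=Q(\overline v)+\int\big(Q(\tilde v-\overline v)+r^2\|\partial_r\tilde v\|^2\big)d\pi$. The last integral is nonnegative, because $Q\geq-\lambda_*\|\cdot\|^2$ and $\lambda_*\leq\beta^2/4$.
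\end{proof}

\section{Analyticity of the reduced energy}\label{s:an}

In this section $\psi$ is a cone of degree $\lambda$ with an isolated singularity, and $p_0=\Pi\psi$. We write $\Lambda=\Lambda(\psi)$, $\Gamma=\Gamma(\psi)$, and we set
\[
\Sigma:=\Gamma\cap S,\qquad H_\Lambda:=\{c\in H:c=0\text{ on }\Lambda\},\qquad\JJ:=\{z\in H_\Lambda:Q(z,\eta)=0\ \ \forall\eta\in H_\Lambda\}.
\]
By (K3), $\Sigma$ is a compact smooth hypersurface of $S'$. If it is empty, all the conditions at points of $\Sigma$ below are void. We fix $0<\alpha<\min\{\alpha_0,1-s\}$.

\begin{teo}\label{t:an}
The function $V$ is real analytic near $p_0$. The kernel of $D^2V(p_0)$ is $\Pi\JJ$, and $\Pi$ is injective on $\JJ$.
\end{teo}

\subsection{The linearized problem}

Let $\mathcal D$ be the space of test functions with compact support in $\R^n\setminus\Lambda$. We regard $-L_av$ as the functional $\eta\mapsto\int\nabla v\cdot\nabla\eta\,d\mu_a$ on $\mathcal D$. For a functional $\ell$ on $\mathcal D$ we set
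\[
[\ell]^*_{y,\rho}:=\sup\Big\{\frac{|\ell(\eta)|}{\mu_a(B_\rho(y))}\,:\,\eta\in\mathcal D,\ \operatorname{supp}\eta\subset B_\rho(y),\ [\nabla\eta]_{y,\rho}\leq1\Big\}.
\]
Let $y\in\Gamma_*:=\Gamma\cap\{1/2\leq|y|\leq2\}$ and $\rho\leq1/4$. If $v$ vanishes on $\Lambda$, the Poincar\'e and Caccioppoli inequalities read
\begin{equation}\label{e:cacc}
[v]_{y,\rho}\leq C\rho[\nabla v]_{y,\rho},\qquad[\nabla v]_{y,\rho/2}\leq C\big(\rho^{-1}[v]_{y,\rho}+[L_av]^*_{y,\rho}\big).
\end{equation}
The function $\psi$ and the components of $\wn\psi$ vanish on $\Lambda$ and are $L_a$-harmonic off $\Lambda$. So \eqref{e:reg} and \eqref{e:cacc} give, for $\nu=\nu(y)$, unit vectors $\tau\in T_y\Gamma$ and $\rho\leq1/8$,
\begin{equation}\label{e:psi}
[\nabla\psi]_{y,\rho}+\sup_{B_\rho(y)}|\partial_\nu\psi|+\rho[\nabla\partial_\nu\psi]_{y,\rho}\leq C\rho^s,\qquad\sup_{B_\rho(y)}|\partial_\tau\psi|+\rho[\nabla\partial_\tau\psi]_{y,\rho}\leq C\rho^{s+\alpha}.
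\end{equation}

For $\phi,b\in\R$ and $\tau\in T_y\Gamma$ we define
\[
P_y(\phi,\tau,b):=b\psi-\xi_y\cdot\nabla\psi,\qquad\xi_y(x):=\big(\phi+\tau\cdot(\wx-y)\big)\nu-\big(\nu\cdot(\wx-y)\big)\tau .
\]
The field $\xi_y$ is an infinitesimal rigid motion of the thin space. Therefore $P_y$ vanishes on $\Lambda$ and is $L_a$-harmonic off $\Lambda$.

\begin{lem}\label{l:exp}
Let $y\in\Gamma_*$, and let $z\in H^1(B_{1/4}(y),\mu_a)$ vanish on $\Lambda$. Assume that $[z]_{y,1/4}\leq1$ and $[L_az]^*_{y,\rho}\leq\rho^{s+\alpha}$ for all $\rho\leq1/4$. Then there is a unique $P=P_y(\phi,\tau,b)$ such that
\[
[z-P]_{y,\rho}+\rho[\nabla(z-P)]_{y,\rho}\leq C\rho^{1+s+\alpha}\qquad\text{for all }\rho\leq1/8 .
\]
Moreover $|\phi|+|\tau|+|b|\leq C$, and $C$ depends only on $\psi$ and $\alpha$.
\end{lem}

\begin{proof}
By \eqref{e:reg}, in $B_\rho(y)$ we have
\[
P_y(\phi,\tau,b)=\omega(y)\big(bU_1-(\phi+\tau\cdot(\wx-y))U_0\big)+O\big(|\phi|\rho^{s+\alpha}+(|\tau|+|b|)\rho^{1+s+\alpha}\big).
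\]
Hence, for $\rho$ smaller than some $\rho_0$,
\begin{equation}\label{e:indep}
[P_y(\phi,\tau,b)]_{y,\rho}\asymp|\phi|\rho^s+(|\tau|+|b|)\rho^{1+s}.
\end{equation}
This gives the uniqueness. Now rescale $B_\rho(y)$ to $B_1$ and rotate $\nu(y)$ to $e_1$. As $\rho\to0$, uniformly in $y$, the space of the functions $P_y$ converges to the space $\mathcal P$ spanned by the slit solutions of degrees $s$ and $1+s$.

We claim that there are $\theta\in(0,1/2)$ and $C_0$ such that, after decreasing $\rho_0$, every $z$ vanishing on $\Lambda$ satisfies
\begin{equation}\label{e:onestep}
\min_P\,[z-P]_{y,\theta\rho}\leq\tfrac12\theta^{1+s+\alpha}[z]_{y,\rho}+C_0\rho[L_az]^*_{y,\rho}\qquad\text{for }\rho\leq\rho_0 .
\end{equation}
Suppose that, for a given $\theta$, this fails along a sequence with $\rho\to0$ and $C_0\to\infty$. We rescale and normalize so that $[z]_{0,1}=1$. Then the right-hand sides of the equations tend to zero. By \eqref{e:cacc} and compactness, a subsequence converges in $L^2(B_{1/2},\mu_a)$ to a slit solution $z_\infty$, and
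\[
\min_{P\in\mathcal P}[z_\infty-P]_{0,\theta}\geq\tfrac12\theta^{1+s+\alpha}.
\]
On the other hand we can expand $z_\infty$ in homogeneous slit solutions, which are orthogonal on spheres. By Lemma~\ref{l:slit} the minimum is at most $C\theta^{2+s}$, with $C$ independent of $\theta$. For small $\theta$ this is a contradiction.

Let $\rho_k:=\theta^k\rho_0$. Iterating \eqref{e:onestep}, we find $P_k$ with $[z-P_k]_{y,\rho_k}\leq C\rho_k^{1+s+\alpha}$. By \eqref{e:indep}, the coefficients $\phi$ of $P_k$ and $P_{k+1}$ differ by at most $C\rho_k^{1+\alpha}$, and the other coefficients by at most $C\rho_k^\alpha$. So $P_k$ converges to some $P$, and $[z-P]_{y,\rho}\leq C\rho^{1+s+\alpha}$. The gradient estimate follows from \eqref{e:cacc}.
\end{proof}

We now introduce two Banach spaces. Let $X$ consist of the $v\in H_\Lambda$ such that for every $y\in\Sigma$ there is a number $b_v(y)$ with
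\[
[\nabla(v-b_v(y)\psi)]_{y,\rho}\leq C\rho^{s+\alpha}\qquad\text{for all }\rho\leq1/8,
\]
where $C$ is independent of $y$. The norm is $\|v\|_H$ plus the least such $C$. The number $b_v(y)$ is unique, linear in $v$, and bounded by $C\|v\|_X$.

Let $Y$ consist of the functionals $\ell$ on $\mathcal D$ which scale like $L_a$ of a $\lambda$-homogeneous function, and for which the norm
\[
\sup\big\{|\ell(\eta)|:\operatorname{supp}\eta\subset B_4\setminus B_{1/4},\ \|\nabla\eta\|_{L^2(\mu_a)}\leq1\big\}+\sup_{y\in\Sigma,\ \rho\leq1/8}\rho^{-s-\alpha}[\ell]^*_{y,\rho}
\]
is finite. By separation of variables, each $\ell\in Y$ corresponds to a bounded functional on $H_\Lambda$. In this correspondence $-L_av$ becomes $Q(v,\cdot)$. For $q\in E$, let $\tilde q$ be its $(\lambda-2)$-homogeneous extension; then $\tilde q\,\mu_a$ becomes $\langle q,\cdot\rangle$. Since $s+\alpha<1$, every locally bounded $(\lambda-2)$-homogeneous density $f$ gives an element $f\mu_a$ of $Y$.

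Whitney's theorem \cite[Chapter VI]{Stein} provides a bounded linear operator
\[
\Ext:C^{1,\alpha}(\Sigma)\times C^{0,\alpha}(\Sigma)\to C^{1,\alpha}(S')
\]
such that $\zeta=\Ext(\phi,h)$ satisfies $\zeta=\phi$ and $\partial_\nu\zeta=h$ on $\Sigma$. We extend $\phi$ and $\zeta$ to be $1$-homogeneous, and we regard $\zeta$ as a function on $\R^n$ independent of $x_n$. Let $\nn(\wx)$ be a smooth $0$-homogeneous vector field on $\R^{n-1}\setminus\{0\}$ which, near $\Gamma$, is the gradient of the signed distance from $\Gamma$. We choose the sign so that $\nn=\nu$ on $\Gamma$. Finally we set $\xi[\phi]:=\Ext(\phi,0)\,\nn$.

\begin{lem}\label{l:dec}
Let $z\in H_\Lambda$ with $L_az\in Y$. Then there is a unique pair $(\phi,v)\in C^{1,\alpha}(\Sigma)\times X$ such that $z=v-\xi[\phi]\cdot\nabla\psi$.
\end{lem}

\begin{proof}
Lemma~\ref{l:exp} gives $P_y=P_y(\phi(y),\tau(y),b(y))$ for every $y\in\Gamma_*$. By uniqueness, $\phi$ is $1$-homogeneous. Here constants may depend on $z$.

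Let $y,y'\in\Gamma_*$ with $\rho:=|y-y'|$ small. Then $[P_y-P_{y'}]_{y,\rho}\leq C\rho^{1+s+\alpha}$. We write
\[
\xi_{y'}(x)\cdot\nu(y)=\bar\phi+\bar\tau\cdot(\wx-y).
\]
Since $D\xi_{y'}$ is antisymmetric, $\bar\tau\in T_y\Gamma$. Since $\Gamma$ is smooth,
\[
\bar\phi=\phi(y')+\tau(y')\cdot(y-y')+O(\rho^2),\qquad\bar\tau=\tau(y')+O(\rho).
\]
The field $\xi_{y'}$ differs from the field associated with $(\bar\phi,\bar\tau)$ at $y$ by a field parallel to $T_y\Gamma$, of size $O(\rho)$ in $B_\rho(y)$. So \eqref{e:psi} gives $[P_{y'}-P_y(\bar\phi,\bar\tau,b(y'))]_{y,\rho}\leq C\rho^{1+s+\alpha}$. From \eqref{e:indep} we deduce
\[
|\phi(y)-\phi(y')-\tau(y')\cdot(y-y')|\leq C\rho^{1+\alpha},\qquad|\tau(y)-\tau(y')|\leq C\rho^\alpha .
\]
Thus $\phi$ is of class $C^{1,\alpha}$, and $\tau$ is its gradient along $\Gamma$.

Set $v:=z+\xi[\phi]\cdot\nabla\psi$, which belongs to $H_\Lambda$. For $y\in\Sigma$,
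\[
v-b(y)\psi=(z-P_y)+(\xi[\phi]-\xi_y)\cdot\nabla\psi .
\]
In $B_\rho(y)$, the component of $\xi[\phi]-\xi_y$ along $\nu(y)$ is $O(\rho^{1+\alpha})$, with gradient $O(\rho^\alpha)$. The other components are $O(\rho)$, with bounded gradient. By \eqref{e:psi} and Lemma~\ref{l:exp}, $v\in X$.

For the uniqueness, suppose that $v=\xi[\phi]\cdot\nabla\psi\in X$. Then $[v]_{y,\rho}\leq C\rho^{1+s}$, while $v=\phi(y)\omega(y)U_0+o(\rho^s)$ in $B_\rho(y)$. Hence $\phi=0$ and $v=0$.
\end{proof}

\subsection{Moving the free boundary}

For small $\phi\in C^{1,\alpha}(\Sigma)$ we define
\begin{equation}\label{e:Phi}
\Phi(x):=(\wx+\zeta(\wx)\nn(\wx),\,x_n),\qquad\zeta:=\Ext\Big(\phi,\sqrt{1+|(I+\phi D\nn)^{-1}\nabla_\Gamma\phi|^2}-1\Big).
\end{equation}
This is a $1$-homogeneous bi-Lipschitz map. The function $\zeta\in C^{1,\alpha}(S')$ depends analytically on $\phi$, and $\zeta=\Ext(\phi,0)+O(\|\phi\|^2_{C^{1,\alpha}})$.

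On $\Sigma$ the matrix $D\nn$ is symmetric and $D\nn\,\nu=0$. Solving $D\Phi^T\nu'=\nu$, we find
\[
\nu':=D\Phi^{-T}\nu=\frac{\nu-(I+\phi D\nn)^{-1}\nabla_\Gamma\phi}{1+\partial_\nu\zeta}.
\]
The second datum in \eqref{e:Phi} was chosen precisely so that
\begin{equation}\label{e:unit}
|\nu'|=1\quad\text{on }\Sigma .
\end{equation}
So $\nu'$ is the unit normal of $\Phi(\Gamma)$.

\begin{prop}\label{p:ift}
There is an analytic map $p\mapsto(\phi_p,v_p)\in C^{1,\alpha}(\Sigma)\times X$, defined near $p_0$ and equal to $(0,\psi)$ at $p_0$, such that $c_p=v_p\circ\Phi^{-1}$. Here $\Phi$ is associated with $\phi_p$. The contact set of $c_p$ is $\Phi(\Lambda)$, and
\begin{equation}\label{e:green}
Q(c_p,\eta)=\langle q_p,\eta\rangle+\int_{S'}g_{c_p}\eta\,d\mathcal H^{n-2}\qquad\text{for all }\eta\in H.
\end{equation}
Moreover, let $\eps:=|p-p_0|$, $y\in\Sigma$, $y':=\Phi(y)$ and $b:=b_{v_p}(y)$. Let $R$ be a rigid motion of the thin space with $Ry=y'$, $DR\,\nu=\nu'$ and $|DR-I|\leq C\eps$. If $x$ is a thin point with $\rho:=|x-y'|\leq\rho_0$ and $|(x-y')\cdot\nu'|\geq\rho/2$, then
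\begin{equation}\label{e:point}
|c_p(x)-b\,\psi(R^{-1}x)|+\rho^{2s}|g_{c_p}(x)-b\,g_\psi(R^{-1}x)|\leq C\eps\rho^{1+s+\alpha}.
\end{equation}
\end{prop}

\begin{proof}
We first solve the equation in the complement of $\Phi(\Lambda)$, and then we check the two sign conditions.

\step{Step 1: An analytic equation.}
Let $J:=\det D\Phi$ and $\bA:=J\,D\Phi^{-1}D\Phi^{-T}$. For $v\in X$ and $p\in E$ we set $q:=K(p-\Pi(v\circ\Phi^{-1}))$ and
\[
\mathcal F(\phi,v,p)(\eta):=\int\bA\nabla v\cdot\nabla\eta\,d\mu_a-\int J\,(\tilde q\circ\Phi)\,\eta\,d\mu_a,\qquad\eta\in\mathcal D .
\]
Since $\Phi$ preserves $x_n$, the equation $\mathcal F=0$ says that $u=v\circ\Phi^{-1}$ solves $-L_au=|x_n|^a\tilde q$ off $\Phi(\Lambda)$. We claim that $\mathcal F$ is analytic with values in $Y$.

Consider the Banach space of symmetric matrix fields of the form $\bA=\operatorname{diag}(\widehat{\bA},J)$ which depend only on $\wx$, are $0$-homogeneous, are of class $C^{0,\alpha}$ on $S'$, and satisfy $\widehat{\bA}\nu\cdot\nu=J$ on $\Sigma$. By \eqref{e:unit}, $\phi\mapsto\bA$ is an analytic map into this space. So for the first term of $\mathcal F$ it is enough to show that it is bounded as a bilinear map of $(\bA,v)$.

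Let $y\in\Sigma$, $b=b_v(y)$, and let $\eta$ be supported in $B_\rho(y)$. We split
\[
\bA\nabla v=(\bA-\bA(y))\nabla v+\bA(y)\nabla(v-b\psi)+b\,\bA(y)\nabla\psi .
\]
The first two terms are $O(\rho^{s+\alpha})$ in the norm $[\,\cdot\,]_{y,\rho}$. For the third one, the condition $\widehat{\bA}\nu\cdot\nu=J$ allows us to write
\[
\bA(y)=J(y)I+\sum_i(\tau_i\otimes h_i+h_i\otimes\tau_i),
\]
where $(\tau_i)$ is an orthonormal basis of $T_y\Gamma$ and the $h_i$ are thin vectors. We use $L_a\psi=0$ and integrate by parts in $\wx$:
\[
\int\bA(y)\nabla\psi\cdot\nabla\eta\,d\mu_a=2\sum_i\int\partial_{\tau_i}\psi\,\partial_{h_i}\eta\,d\mu_a .
\]
By \eqref{e:psi}, $\partial_{\tau_i}\psi=O(\rho^{s+\alpha})$. This proves the bilinear bound.

We turn to the second term. For a homogeneous polynomial $\pi$, the number $\langle v\circ\Phi^{-1},\pi\rangle$ is a fixed multiple of $\int v\,\big((\pi e^{-|\cdot|^2})\circ\Phi\big)J\,d\mu_a$. Hence $q$ is analytic in $(\phi,v,p)$. The function $\tilde q$ is real analytic in $\R^n\setminus\{0\}$. So $J\,(\tilde q\circ\Phi)$ is analytic with values in $L^\infty(S)$, and the claim follows.

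\step{Step 2: The linearization.}
We have $\mathcal F(0,\psi,p_0)=0$, with $q=0$. The derivative of $\bA$ at $0$ in the direction $\phi$ is $\dot{\bA}=(\operatorname{div}\xi)I-D\xi-D\xi^T$, where $\xi=\xi[\phi]$. We have the identity
\[
\dot{\bA}\nabla\psi\cdot\nabla\eta+\nabla(\xi\cdot\nabla\psi)\cdot\nabla\eta+\nabla\psi\cdot\nabla(\xi\cdot\nabla\eta)=\operatorname{div}\big((\nabla\psi\cdot\nabla\eta)\,\xi\big).
\]
The last two terms have zero integral with respect to $\mu_a$, because $L_a\psi=0$ off $\Lambda$ and $\xi_n=0$. Therefore the differential of $\mathcal F$ with respect to $(\phi,v)$, seen as a functional on $H_\Lambda$, is
\begin{equation}\label{e:lin}
(\phi,v)\longmapsto Q(z,\cdot)+K\langle\Pi z,\cdot\rangle,\qquad z:=v-\xi[\phi]\cdot\nabla\psi .
\end{equation}
By coercivity, each $\ell\in Y$ is the right-hand side of \eqref{e:lin} for exactly one $z\in H_\Lambda$, and then $L_az\in Y$. By Lemma~\ref{l:dec}, the map \eqref{e:lin} is an isomorphism of $C^{1,\alpha}(\Sigma)\times X$ onto $Y$. The analytic implicit function theorem now gives $(\phi_p,v_p)$. We set $u:=v_p\circ\Phi^{-1}$.

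\step{Step 3: The estimate \eqref{e:point} for $u$.}
Since $\|v_p-\psi\|_X\leq C\eps$, we have $|b-1|\leq C\eps$ and $[v_p-b\psi]_{y,\rho}\leq C\eps\rho^{1+s+\alpha}$. In $B_\rho(y')$,
\[
\Phi^{-1}x-R^{-1}x=\big(D\Phi(y)^{-1}-DR^T\big)(x-y')+O(\eps\rho^{1+\alpha}).
\]
The linear term is $O(\eps\rho)$. It is orthogonal to $\nu$, because $D\Phi(y)^{-T}\nu=\nu'=DR\,\nu$. By \eqref{e:psi} we get $|\psi\circ\Phi^{-1}-\psi\circ R^{-1}|\leq C\eps\rho^{1+s+\alpha}$ in $B_\rho(y')$. Thus
\[
[u-b\,\psi\circ R^{-1}]_{y',\rho}\leq C\eps\rho^{1+s+\alpha}.
\]
The hypersurfaces $\Phi(\Gamma)$ and $R\Gamma$ are uniformly $C^{1,\alpha}$ and have normal $\nu'$ at $y'$. If $x$ is as in the statement and $\rho_0$ is small, the thin part of $B_{\rho/8}(x)$ is therefore contained in both $\Phi(\Lambda)$ and $R\Lambda$, or it meets neither of them. Since $|q|\leq C\eps$ and $1+s+\alpha<2$, (K4) gives \eqref{e:point} with $u$ in place of $c_p$.

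\step{Step 4: The sign conditions.}
We apply (K4) in the same way to $\psi-\omega(y)U_1$, using \eqref{e:reg}. At the points $R^{-1}x$ of Step 3 we obtain $\psi\geq C^{-1}\rho^{1+s}$ outside $\Lambda$, and $g_\psi\asymp\rho^{1-s}$ inside $\Lambda$.

Take for $y'$ the point of $\Phi(\Gamma)$ nearest to $x$, and use homogeneity. Step 3 then shows that, in a fixed conical neighbourhood of $\Phi(\Gamma)$ in the thin space, $u>0$ outside $\Phi(\Lambda)$ and $g_u>0$ in the interior of $\Phi(\Lambda)$.

Away from $\Gamma$ we have $\psi>0$ on $S'\setminus\Lambda$, and $g_\psi>0$ on $S'\cap\Lambda$ by assumption. Moreover $u\to\psi$ in $L^2_{loc}(\mu_a)$ as $p\to p_0$. By (K4), the same signs hold for $u$ on the rest of $S'$ when $\eps$ is small.

Next we integrate by parts against a smooth function, cut off at distance $\rho$ from $\Phi(\Gamma)$. Since $[\nabla u]_{y',\rho}\leq C\rho^s$, the error due to the cut-off is $O(\rho^{s-1}\rho^{2+a})=O(\rho^{2-s})$. So \eqref{e:green} holds for $u$ and $q$. Together with $u\geq0$, $g_u\geq0$ and $ug_u=0$ on $S'$, this gives \eqref{e:vi}. Hence $u=c_p$ and $q=q_p$.
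\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:an}]
By Proposition~\ref{p:ift}, $\nabla V(p)=2q_p$ is analytic. We differentiate $\mathcal F=0$ at $p_0$ in a direction $\dot p$ and use \eqref{e:lin}. The function $z=\dot v-\xi[\dot\phi]\cdot\nabla\psi$ is the unique solution in $H_\Lambda$ of
\[
Q(z,\eta)=K\langle\dot p-\Pi z,\eta\rangle\qquad\text{for all }\eta\in H_\Lambda,
\]
and $D^2V(p_0)\dot p=2K(\dot p-\Pi z)$. So $\dot p$ is in the kernel if and only if $\dot p=\Pi z'$ for some $z'\in\JJ$, and in that case $z=z'$. Finally, $\|z\|_*^2=K\|\Pi z\|^2$ on $\JJ$, so $\Pi$ is injective there.
\end{proof}

\section{The epiperimetric inequality and its consequences}\label{s:epi}

\subsection{Epiperimetric inequality}

\begin{proof}[Proof of Theorem~\ref{t:epi}]
By Theorem~\ref{t:an} and the gradient inequality of \L ojasiewicz for analytic functions \cite{Loj}, there are $\gamma\in(0,1)$ and $\delta>0$ such that
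\begin{equation}\label{e:loj}
|V(p)|^{1+\gamma}\leq C|\nabla V(p)|^2\qquad\text{for }|p-p_0|\leq\delta .
\end{equation}
Let $c$ be as in the statement, and let $p$ and $D$ be as in Lemma~\ref{l:comp}. Then $|p-p_0|\leq\delta$, so $|V(p)|^{1+\gamma}\leq CD$. We have $\beta|W(c)|\leq D+|V(p)|$ and $|W(c)|\leq1$. Therefore $|W(c)|^{1+\gamma}\leq CD$, and the second estimate of Lemma~\ref{l:comp} concludes the proof.
\end{proof}

\subsection{Decay of the boundary adjusted energy}

\begin{prop}\label{p:decay}
Assume that the inequality of Theorem~\ref{t:epi} holds at $\psi$ with constants $\delta,\kappa,\gamma$. Let $u$ be a solution in $B_1$ with $\|w(t)-\psi\|\leq\delta$ and $|W(t)|\leq1/2$ for $t\in[t_1,t_2]$. Then
\begin{equation}\label{e:ode}
-W'\geq C^{-1}|W|^{1+\gamma}\quad\text{a.e. in }[t_1,t_2],\qquad\int_{t_1}^{t_2}\|w'\|\,dt\leq C\Big(|W(t_1)|^{\frac{1-\gamma}2}+|W(t_2)|^{\frac{1-\gamma}2}\Big).
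\end{equation}
\end{prop}

\begin{proof}
Let $c$ be the $\lambda$-homogeneous extension of $w(t)$, and set $\Delta:=W(c)-W(t)$. By \eqref{e:weiss}, $-W'=2\beta\Delta$.

If $|W(c)|>1$, then $\Delta\geq1/2$. Otherwise we use that $u_{0,e^{-t}}$ minimizes $W$ in $\mathfrak A_c$. This gives $\Delta\geq\kappa|W(c)|^{1+\gamma}$, and so $|W(t)|\leq\Delta+(\Delta/\kappa)^{1/(1+\gamma)}$. In both cases $\Delta\geq C^{-1}|W(t)|^{1+\gamma}$.

Since $2\|w'\|^2=-W'$, we deduce $\|w'\|\leq C(-W')|W|^{-(1+\gamma)/2}$ where $W\neq0$. On the set where $W=0$ we have $w'=0$ a.e. The second estimate follows by integration, because $W$ is monotone.
\end{proof}

\subsection{Uniqueness of blow-ups}

\begin{proof}[Proof of Theorem~\ref{t:uniq}]
(i) Let $r_k\to0$ be radii along which $v^k:=u(x_0+r_k\,\cdot)/\|u(x_0+r_k\,\cdot)\|$ converges to $\psi$. We may take $\delta\leq1/2$. Let $w$ and $W$ refer to the solution $v^k$. Then $W(t)\geq0$ for all $t$, by the monotonicity of the frequency. Also $W(0)=N^{x_0}(r_k,u)-\lambda\to0$ and $w(0)\to\psi$.

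Fix $k$ so large that $W(0)\leq1/2$ and $\|w(0)-\psi\|+2CW(0)^{(1-\gamma)/2}<\delta$, with $C$ as in \eqref{e:ode}. By \eqref{e:ode}, $\|w(t)-\psi\|$ can never reach $\delta$. So \eqref{e:ode} holds on $[0,\infty)$, and
\[
W(t)\leq Ct^{-1/\gamma},\qquad\int_t^\infty\|w'\|\leq Ct^{-\frac{1-\gamma}{2\gamma}}.
\]
Thus $w(t)$ has a limit, which is nonzero because it is within $\delta$ of $\psi$. Hence $u_{x_0,r}$ converges to a cone $\psi_0$. This is a positive multiple of $\psi$, since $\psi$ is a blow-up. By (K1), the estimate on $S$ at radius $2r$ gives the uniform estimate in $B_1$ at radius $r$.

Suppose that non-regular points $x_j\in\Gamma(u)\setminus\{x_0\}$ converge to $x_0$. We rescale by $|x_j-x_0|$. By (K2) we obtain a point of $\Lambda(\psi)\cap S$ at which $\psi$ has frequency at least $2$. But the frequency of $\psi$ is $1+s$ on $\Gamma(\psi)\cap S$, and it is $2s$ where $g_\psi>0$. This is a contradiction.

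(ii) Let $\psi'$ be a cone of degree $\lambda'$. By (K1), $\|2^{-\lambda'}\psi'-2^{-\lambda}\psi\|\leq\|\psi'-\psi\|$. So $\lambda'\to\lambda$ as $\psi'\to\psi$. For $u=\psi'$ we have $W=(\lambda'-\lambda)\|w\|^2$ and $-W'=2(\lambda'-\lambda)^2\|w\|^2$. Then \eqref{e:ode}, for small $t$, gives $|\lambda'-\lambda|^2\geq C^{-1}|\lambda'-\lambda|^{1+\gamma}$. This forces $\lambda'=\lambda$ when $\psi'$ is close to $\psi$. The last assertion follows from the separability of $L^2(S,\sigma)$.
\end{proof}

\section{Half-space cones}\label{s:half}

In this section $n\geq4$, $\wx=(x_1,y)$, $\Lambda=\{x_1\leq0,\,x_n=0\}$, and $\Sigma$ is the unit sphere of $\R^{n-2}$. By Lemma~\ref{l:slit} and (K1), a cone with contact set $\Lambda$ has the form
\[
\psi=\sum_{k\geq1}Z_k[A_k].
\]
On the thin space we then have $\psi=(x_1)_+^{1+s}F_+$ and $g_\psi=(x_1)_-^{1-s}F_-$. Here $F_\pm$ are homogeneous polynomials, and $F_\pm(0,y)$ are positive multiples of $A_1(y)$.

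Consequently, a sum of this form is a half-space cone with an isolated singularity if and only if $F_\pm>0$ on $S'\cap\{\pm x_1\geq0\}$. This is an open condition. It implies that $A_1>0$ on $\Sigma$, so $A_1$ has even degree $2m-2$ and $\lambda=2m-1+s$. Conversely, if $m\geq2$ and $A_1>0$ on $\Sigma$, the condition holds for $Z_1[A_1]+CU_{2m-1}$ with $C$ large.

The space $\JJ$ consists of the sums $z=\sum_{k=0}^{2m-1}Z_k[B_k]$. Note that $A_k$ and $B_k$ have degree $2m-1-k$. So they are even functions of $y$ for odd $k$, and odd functions of $y$ for even $k$.

\subsection{The quartic term}

Let $\chi$ be smooth and even on $\Sigma$, extended to be $2m$-homogeneous. There is a unique function $h(d,y)$, harmonic in the half-space $\{d>0\}$ of $\R^{n-1}$, which is $2m$-homogeneous, even in $y$, and satisfies $h(0,\cdot)=\chi$. Indeed, the solutions with zero datum are harmonic polynomials of degree $2m$ which are odd in $d$, and these are odd in $y$. The function $h$ is smooth up to $\{d=0\}$ away from the origin. We set $\NN\chi:=-\partial_dh(0,\cdot)$, which is an even function.

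\begin{lem}\label{l:N}
We have $\int_\Sigma\chi\,\NN\chi\geq0$, with equality if and only if $\chi$ is a polynomial.
\end{lem}

\begin{proof}
Write $\chi=\chi'+\chi''$, where $\chi'$ collects the spherical harmonics of degree at most $2m$. Then $\chi'$ is a homogeneous polynomial of degree $2m$. Its harmonic extension is a polynomial which is even in $d$, so $\NN\chi'=0$.

The operator $\NN$ commutes with rotations. If $h''$ is the extension of $\chi''$, we therefore have
\[
\int_\Sigma\chi\,\NN\chi=\int_{\mathbb S^{n-2}\cap\{d>0\}}\big(|\nabla_\theta h''|^2-2m(2m+n-3)(h'')^2\big).
\]
The even reflection of $h''$ is orthogonal on $\mathbb S^{n-2}$ to all polynomials of degree at most $2m$. So the right-hand side is positive unless $\chi''=0$.
\end{proof}

\begin{prop}\label{p:quartic}
Let $\psi$ be a half-space cone as above, with an isolated singularity. Let $p(\eps)$ be an analytic curve in $E$ with $p(0)=\Pi\psi$ and $p'(0)=\Pi z$, where $z=\sum Z_k[B_k]\in\JJ$. Write $q_{p(\eps)}=\eps^2q_2+\eps^3q_3+\cdots$. Then $q_2$ is orthogonal to $\JJ$. If $q_2=0$, then
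\[
V(p(\eps))=s\kappa_s\,\eps^4\int_\Sigma\chi\,\NN\chi+O(\eps^5),\qquad\chi:=\frac{B_0^2}{2A_1}.
\]
\end{prop}

\begin{proof}
We apply Proposition~\ref{p:ift} with $\nn=e_1$. The free boundary of $c_{p(\eps)}$ is the graph $\{x_1=\phi_\eps(y)\}$. We denote by $\phi_k$, $\zeta_k$, $v_k$, $b_k$ the Taylor coefficients in $\eps$ of $\phi_\eps$, $\zeta$, $v_{p(\eps)}$ and $b_\eps:=b_{v_{p(\eps)}}$. Near $\Sigma$ we have
\[
\zeta_1-\phi_1(y)=O(|x_1|^{1+\alpha}),\qquad\nabla(\zeta_1-\phi_1)=O(|x_1|^\alpha),\qquad\zeta_2-\phi_2(y)=O(|x_1|).
\]

\step{Step 1: First order.}
By the proof of Theorem~\ref{t:an}, $v_1=z+\zeta_1\partial_1\psi$. So near $\Sigma$
\[
v_1=(B_0+\phi_1A_1)U_0+(B_1+\phi_1A_2)U_1+O(d^{1+s+\alpha}).
\]
Since $v_1\in X$, we obtain
\begin{equation}\label{e:first}
\phi_1=-B_0/A_1,\qquad b_1=(B_1+\phi_1A_2)/A_1 .
\end{equation}
Thus $\phi_1$ is odd, $b_1$ is even, and $\chi=\frac12A_1\phi_1^2$ is even.

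\step{Step 2: Second order.}
For $\eta\in C_c^\infty(\R^n\setminus\{0\})$ we have
\[
\int c_{p(\eps)}\,\eta\,d\mu_a=\int v_{p(\eps)}\,\eta(x+\zeta e_1)\,(1+\partial_1\zeta)\,d\mu_a .
\]
This is a smooth function of $\eps$. Its coefficient of $\eps^2$ is
\[
\int\Big(v_2\eta+v_1\partial_1(\zeta_1\eta)+\psi\,\partial_1\big(\zeta_2\eta+\tfrac12\zeta_1^2\partial_1\eta\big)\Big)d\mu_a=\int\psi_2\,\eta\,d\mu_a,
\]
where, after integrating by parts and inserting the expression of $v_1$,
\[
\psi_2=v_2-\zeta_2\partial_1\psi-\zeta_1\partial_1z-\tfrac12\zeta_1^2\partial_1^2\psi .
\]
We take $|x_n|^{-a}L_a\eta$ as test function, with $\eta\in\mathcal D$. This shows that $-L_a\psi_2=|x_n|^a\tilde q_2$ off $\Lambda$, in the sense of distributions.

Let $U_{-1}:=\partial_1U_0=sU_0/d$. By \eqref{e:first},
\[
-\zeta_1B_0-\tfrac12\zeta_1^2A_1=\chi-\tfrac12A_1(\zeta_1-\phi_1)^2 .
\]
Hence $\psi_2-\chi U_{-1}$ is of class $H^1(\mu_a)$ near $\Sigma$, with zero trace on $\Lambda$. Moreover
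\begin{equation}\label{e:psi2}
\psi_2=\chi U_{-1}-\big(A_1\phi_2+B_1\phi_1+\tfrac12A_2\phi_1^2\big)U_0+v_2+O(d^{s+\alpha}).
\end{equation}

For every function $G(d,y)$ we have
\[
L_a(U_0G)=|x_n|^aU_0\Big(\partial_d^2G+\frac2d\partial_dG+\Delta_yG\Big)=|x_n|^a\frac{U_0}d\,(\partial_d^2+\Delta_y)(d\,G).
\]
Let $h$ be the harmonic extension of $\chi$. Then $\Psi:=U_{-1}\,h(d,y)$ is $\lambda$-homogeneous and $L_a$-harmonic off $\Lambda$. Near $\Sigma$,
\[
\Psi=\chi U_{-1}-s\,\NN\chi\,U_0+O(d^{1+s}),
\]
and $\Psi-\chi U_{-1}$ is of class $H^1(\mu_a)$. It follows that $\psi_2-\Psi\in H_\Lambda$ and
\[
Q(\psi_2-\Psi,\eta)=\langle q_2,\eta\rangle\qquad\text{for all }\eta\in H_\Lambda .
\]
Taking $\eta\in\JJ$ we find that $q_2$ is orthogonal to $\JJ$.

From now on we assume $q_2=0$. Then $\psi_2-\Psi\in\JJ$, so its coefficient of $U_0$ is an odd polynomial. We compare with \eqref{e:psi2}, recalling that $[v_2]_{y,\rho}\leq C\rho^{1+s}$ for $y\in\Sigma$. The function $B_1\phi_1+\frac12A_2\phi_1^2$ is odd. Therefore
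\begin{equation}\label{e:second}
\text{the even part of }A_1\phi_2\text{ equals }s\,\NN\chi .
\end{equation}

\step{Step 3: Third order.}
Let $c:=c_{p(\eps)}$. We have $Q(z,c)=\int_{S'}g_z\,c$. Indeed $c$ is bounded, and a cut-off at distance $\rho$ from $\Sigma$ produces an error $O(\rho^{1-s})$. Subtracting \eqref{e:green} with $\eta=z$, we obtain
\begin{equation}\label{e:strip}
\langle q_{p(\eps)},z\rangle=\int_{S'}(c\,g_z-g_c\,z)\,d\mathcal H^{n-2}.
\end{equation}
The integrand is supported in the strip between $x_1=0$ and $x_1=\phi_\eps(y)$. By homogeneity we can integrate over $y\in\Sigma$ and $x_1\in\R$, with a weight $1+O(\eps^2)$.

We use \eqref{e:point} at $x=(\phi_\eps(y)+\tau,y,0)$, where $|\tau|\leq C|\eps|$. Since $\nu'\cdot e_1=1+O(\eps^2)$, we have $R^{-1}x=(\tau+O(\eps^2\tau),\,y+O(\eps\tau),\,0)$. Hence
\begin{align*}
c(x)&=b_\eps\big(A_1f_1(\tau)+A_2f_2(\tau)\big)+O(|\eps|^{1+\alpha}|\tau|^{1+s}),\\
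g_c(x)&=b_\eps\big(A_1g_1(\tau)+A_2g_2(\tau)\big)+O(|\eps|^{1+\alpha}|\tau|^{1-s}).
\end{align*}
On the thin space we also have
\[
z=B_0f_0+B_1f_1+O(|x_1|^{2+s}),\qquad g_z=B_0g_0+B_1g_1+O(|x_1|^{2-s}).
\]
Euler's Beta integral gives, for both signs of $\phi$,
\[
\int_\R\big(f_k(x_1-\phi)g_l(x_1)-g_k(x_1-\phi)f_l(x_1)\big)dx_1=(-1)^k\kappa_s\frac{\phi^{k+l+1}}{(k+l+1)!}.
\]
So \eqref{e:strip} becomes
\[
\langle q_{p(\eps)},z\rangle=\kappa_s\int_\Sigma\Big(-\frac12b_\eps A_1B_0\,\phi_\eps^2+\frac16(A_2B_0-A_1B_1)\,\phi_\eps^3\Big)+O(|\eps|^{3+\alpha}).
\]
We expand in $\eps$. The functions $A_1B_0\phi_1^2$, $b_1A_1B_0\phi_1^2$ and $(A_2B_0-A_1B_1)\phi_1^3$ are odd, so their integrals vanish. By \eqref{e:first} and \eqref{e:second}, what remains is
\[
\langle q_3,z\rangle=-\kappa_s\int_\Sigma A_1B_0\,\phi_1\phi_2=2\kappa_s\int_\Sigma\chi\,A_1\phi_2=2s\kappa_s\int_\Sigma\chi\,\NN\chi .
\]
Finally $\frac d{d\eps}V(p(\eps))=2\langle q_{p(\eps)},p'(\eps)\rangle=2\eps^3\langle q_3,z\rangle+O(\eps^4)$, and we integrate in $\eps$.
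\end{proof}

\subsection{The optimal exponent}

From now on $\psi$ is as in Theorem~\ref{t:half}. Let $M\subset E$ be the image under $\Pi$ of the half-space cones of degree $\lambda$ close to $\psi$. They are parametrized by the polynomials $A_k$ and by the normal to the free boundary. They all satisfy the assumptions made on $\psi$, because having no repeated factor is an open condition.

The derivative of $\psi$ along the rotation in the plane $(x_1,y_i)$ has $B_0=\pm y_iA_1$. So $M$ is an analytic manifold, and
\begin{equation}\label{e:TM}
T_{p_0}M=\Pi\{z\in\JJ\,:\,A_1\text{ divides }B_0\}.
\end{equation}
The same formula holds at every point of $M$, in rotated coordinates. Since $n\geq4$ and $m\geq2$, the space $T_{p_0}M$ is strictly smaller than $\Pi\JJ$.

We split $E=E_-\oplus E_0\oplus E_+$ according to the sign of the eigenvalues of $D^2V(p_0)$. By the implicit function theorem, near $p_0$ the set
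\[
\RR:=\{p:\nabla V(p)\in E_0\}
\]
is an analytic graph over $E_0$. It contains $M$. Every $p$ near $p_0$ can be written uniquely as $p=\bar p+k$, with $\bar p\in\RR$ and $k\in E_-\oplus E_+$. As $\nabla V(\bar p)$ is orthogonal to $k$, we have, uniformly as $p\to p_0$,
\begin{equation}\label{e:split}
V(p)=V(\bar p)+\tfrac12\langle D^2V(p_0)k,k\rangle+o(|k|^2),\qquad|k|+|\nabla V(\bar p)|\leq C|\nabla V(p)|.
\end{equation}

\begin{lem}\label{l:shape}
For $\bar p\in\RR$ near $p_0$ we have $V(\bar p)\asymp\dist(\bar p,M)^4$ and $|\nabla V(\bar p)|\asymp\dist(\bar p,M)^3$.
\end{lem}

\begin{proof}
Let $p_*\in M$. The kernel of $D^2V(p_*)$ is contained in $T_{p_*}\RR$. By Theorem~\ref{t:an} both spaces have the dimension of $\JJ$, so they coincide.

For small $j\in T_{p_*}\RR$ orthogonal to $T_{p_*}M$, let $p(p_*,j)$ be the projection of $p_*+j$ onto $\RR$ along $E_-\oplus E_+$. Then $p(p_*,j)=p_*+j+O(|j|^2)$. These are analytic coordinates on $\RR$, and $\dist(p(p_*,j),M)\asymp|j|$.

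We apply Proposition~\ref{p:quartic} at $p_*$ to the curve $\eps\mapsto p(p_*,\eps j)$. The vector $q_2$ belongs to $E_0$ and is orthogonal to $T_{p_*}\RR$, which is close to $E_0$. So $q_2=0$. By analyticity in $(p_*,j)$ we get, uniformly,
\[
V(p(p_*,j))=F_{p_*}(j)+O(|j|^5),
\]
where $F_{p_*}$ is the quartic form given by Proposition~\ref{p:quartic}.

By Lemma~\ref{l:N}, $F_{p_*}\geq0$, and $F_{p_*}(j)=0$ only if $A_1$ divides $B_0^2$. Since $A_1$ has no repeated factor, it then divides $B_0$, and $j=0$ by \eqref{e:TM}. Hence $F_{p_*}(j)\asymp|j|^4$.

Differentiating the expansion in the radial direction of $j$ gives $|\nabla V|\geq C^{-1}|j|^3$. The opposite bound holds because $q_2=0$ on all these curves.
\end{proof}

Combining Lemma~\ref{l:shape} with \eqref{e:split}, we obtain for all $p$ near $p_0$
\begin{equation}\label{e:sharp}
|V(p)|^{3/2}\leq C|\nabla V(p)|^2,\qquad V(p)\leq C\big(\dist(p,M)^4+|\nabla V(p)|^2\big).
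\end{equation}
Moreover every critical point of $V$ near $p_0$ lies on $M$.

\begin{proof}[Proof of Theorem~\ref{t:half}(i) and of the first part of (ii)]
The first inequality in \eqref{e:sharp} is \eqref{e:loj} with $\gamma=1/2$. So Theorem~\ref{t:epi} holds with this exponent.

A cone $\psi'$ close to $\psi$ has degree $\lambda$, by Theorem~\ref{t:uniq}(ii). So $\Pi\psi'$ is a critical point of $V$, and it lies on $M$. Hence $\psi'=c_{\Pi\psi'}$ is a half-space cone.
\end{proof}

\subsection{Slowly converging solutions}

\begin{proof}[Proof of Theorem~\ref{t:half}(iii) and of the second part of (ii)]
Fix a small $\rho>0$. Then fix $\bar p\in\RR\setminus M$ such that $\ell:=|\bar p-p_0|$ is much smaller than $\rho$ and $\dist(\bar p,M)\asymp\ell$. For $e$ in the ball $\mathbb D:=\{e\in E_-:|e|\leq\rho\}$, let $c^e:=c_{\bar p+e}$, and let $u^e$ be the solution in $B_1$ with boundary datum $c^e$. We write $w^e(t)$ and $W^e(t)$ for the quantities in \eqref{e:weiss}.

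The map $e\mapsto u^e$ is continuous in $H^1(B_1,\mu_a)$. This follows from strict convexity, on using $\max\{u^e+c^{e'}-c^e,\min\{c^{e'},u^e\}\}$ as a competitor for $u^{e'}$. By minimality, \eqref{e:split} and Lemma~\ref{l:shape},
\begin{equation}\label{e:start}
\beta W^e(0)\leq Q(c^e)\leq V(\bar p+e)\leq C\ell^4-C^{-1}|e|^2 .
\end{equation}

\step{Step 1: For some $e\in\mathbb D$ we have $W^e(t)\geq0$ for all $t$.}
Suppose not. By compactness there is $\eta>0$, as small as we like, such that every $W^e$ takes a value less than $-\eta$. By \eqref{e:start} we may also assume that $W^e(0)\leq-\eta$ for $e\in\partial\mathbb D$. Set
\[
T(e):=\min\{t\geq0:W^e(t)\leq-\eta\}.
\]
By Proposition~\ref{p:decay}, $w^e$ stays in a small neighbourhood of $\psi$ on $[0,T(e)]$. The same proposition shows that $W^e$ is strictly decreasing just after $T(e)$. So $T$ is continuous, and it vanishes on $\partial\mathbb D$.

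Let $v^e:=(u^e)_{0,\exp(-T(e))}$ and $\Theta(e):=\Pi\overline{v^e}$, with the notation of Lemma~\ref{l:mean}. The map $\Theta$ is continuous. By (K1), $\|\overline{v^e}-\psi\|\leq C\|w^e(T(e))-\psi\|$, so $\Theta(e)$ is close to $p_0$. By Lemma~\ref{l:mean}, $V(\Theta(e))<0$.

On $\partial\mathbb D$ the map $\Theta$ is homotopic to $e\mapsto\bar p+e$, within the set $\{V<0\}$ and near $p_0$. To see this, first join $u^e$ to the homogeneous function $c^e$ by a segment. The functional $W$ is convex on $\mathfrak A_{c^e}$, so $W\leq W(c^e)<0$ along this segment. By Lemma~\ref{l:mean} we obtain a path in $\{V<0\}$ from $\Theta(e)$ to $\Pi c^e$. Then join $\Pi c^e$ to $\bar p+e$ by a segment. For $p$ on this segment,
\[
V(p)\leq\GG_p(c^e)\leq\GG_{\bar p+e}(c^e)=V(\bar p+e)<0 .
\]

Let $\Xi(p)$ be the component in $E_-$ of the vector $k$ in \eqref{e:split}. If $\Xi(p)=0$, then $V(p)\geq0$, by \eqref{e:split} and Lemma~\ref{l:shape}. Also $\Xi(\bar p+e)=e$. So $\Xi\circ\Theta$ maps $\mathbb D$ into $E_-\setminus\{0\}$, and on $\partial\mathbb D$ it is homotopic to the identity in $E_-\setminus\{0\}$. This contradicts Brouwer's theorem.

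\step{Step 2: The upper bound.}
Take $e$ as in Step 1, and drop it from the notation. By \eqref{e:start}, $|e|\leq C\ell^2$ and $W(0)\leq C\ell^4$. We argue as in the proof of Theorem~\ref{t:uniq}, with $\gamma=1/2$. The curve $w(t)$ stays within $C\ell$ of $\psi$ and converges to a cone $\psi_0$, with
\[
\|w(t)-\psi_0\|\leq Ct^{-1/2}.
\]
By part (i) and its proof, $\psi_0$ is a half-space cone and $\Pi\psi_0\in M$.

\step{Step 3: The lower bound.}
Let $\eps(t):=\dist(\Pi w(t),M)$. Then $\eps(t)\leq\|w(t)-\psi_0\|$, and so $\eps(t)\to0$. We have $\Pi w(0)=\bar p+e-q_{\bar p+e}/K$, and $|q_{\bar p+e}|\leq C(\ell^3+|e|)\leq C\ell^2$. Therefore $\eps(0)\asymp\ell$, and $W(0)\leq C\eps(0)^4$.

Let $D$ be the quantity of Lemma~\ref{l:comp} for $c=w(t)$. By that lemma and \eqref{e:weiss}, $-W'\geq2\beta\kappa_0D$. By the same lemma and \eqref{e:sharp},
\[
\beta W\leq Q(w)=V(\Pi w)+D\leq C(\eps^4+D).
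\]
Together with \eqref{e:weiss} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{e:two}
W'\leq-c_0\,(W-C_0\eps^4),\qquad|\eps(t')-\eps(t)|^2\leq\tfrac12(t'-t)\,W(t)\quad\text{for }t\leq t',
\end{equation}
where $c_0,C_0>0$ are independent of $\ell$. We fix $C_1\geq32C_0$ such that $W(0)\leq C_1\eps(0)^4$, and $L$ such that $\exp(-c_0L)\leq1/32$. These constants are also independent of $\ell$.

Let $\eps_k:=2^{-k}\eps(0)$, and let $t_k$ be the first time at which $\eps=\eps_k$. We claim that $W(t_k)\leq C_1\eps_k^4$ for all $k$. This holds for $k=0$. If it holds for $k$, then $W(t_k)\leq16C_1\eps_{k+1}^4$, and the second inequality in \eqref{e:two} gives
\begin{equation}\label{e:times}
t_{k+1}-t_k\geq\frac1{8C_1\eps_{k+1}^2}.
\end{equation}
The right-hand side is at least $L$ if $\ell$ is small. By the second inequality in \eqref{e:two} again, on $[t_{k+1}-L,t_{k+1}]$ we have
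\[
\eps\leq\eps_{k+1}+(8LC_1)^{1/2}\eps_{k+1}^2\leq2\eps_{k+1}.
\]
We integrate the first inequality in \eqref{e:two} on this interval:
\[
W(t_{k+1})\leq16C_0\,\eps_{k+1}^4+\exp(-c_0L)\,16C_1\eps_{k+1}^4\leq C_1\eps_{k+1}^4 .
\]
This proves the claim, and hence \eqref{e:times} for all $k$.

Now let $t\in[t_k,t_{k+1}]$ with $k\geq1$. Then $t\geq(8C_1\eps_k^2)^{-1}$ and $\eps(t)\geq\eps_k/2$. Thus
\[
\|w(t)-\psi_0\|\geq\eps(t)\geq(32C_1t)^{-1/2}.
\]
Since $t=|\log r|$ and $\ell$ is arbitrarily small, this proves (iii).

Finally, suppose that Theorem~\ref{t:epi} holds at $\psi$ with some $\gamma<1/2$. We may assume $\gamma>0$. For small $\ell$, Proposition~\ref{p:decay} applies to the solution just constructed and gives $\|w(t)-\psi_0\|\leq Ct^{-(1-\gamma)/(2\gamma)}=o(t^{-1/2})$. This contradicts (iii), and completes the proof of (ii).
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{l:slit}]
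We first work in the two variables $(x_1,x_n)$. Let $\tau:=x_1/d$. A direct computation shows that $U_0\,d^k\pi(\tau)$ is $L_a$-harmonic off the slit when
\[
(1-\tau^2)\pi''+2(s-\tau)\pi'+k(k+1)\pi=0 .
\]
This is the equation of the Jacobi polynomial $P_k^{(-s,s)}$. These polynomials are complete for the weight $(1-\tau)^{-s}(1+\tau)^sd\tau$, which is a multiple of $U_0^2|x_n|^a\,d\mathcal H^1$ on the upper half circle. So we have found a complete system of eigenfunctions on the slit circle. Every homogeneous slit solution in the plane is therefore a multiple of one of the functions $U_0\,d^kP_k^{(-s,s)}(\tau)$.

Since $P_k^{(-s,s)}(1)\neq0$, we can normalize these functions to have trace $f_k$. This defines $U_k$. The function $\partial_1U_{k+1}$ is a slit solution of degree $s+k$ with trace $f_k$, so it equals $U_k$. For $x_1<0$ and $x_n\to0$ we have $d+x_1\sim x_n^2/(2|x_1|)$. This gives the formula for $g_0$. The formula for $g_k$ follows from $g_{k+1}'=g_k$ and homogeneity.

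We have $L_a(d^{2i}U_k)=2i(2i+2k+1)\,d^{2i-2}U_k|x_n|^a$ off the slit. So $Z_k[B]$ is a slit solution in $\R^n$ if we set
\[
c_{k,0}=1,\qquad c_{k,i}=-\frac{c_{k,i-1}}{2i(2i+2k+1)}.
\]

Conversely, let $z$ be a homogeneous slit solution in $\R^n$. By difference quotients, its derivatives in $y$ are homogeneous slit solutions. Slit solutions are locally bounded, so those of negative degree vanish. Hence $z$ is a polynomial in $y$. The coefficients of its part of highest degree in $y$ are slit solutions in the plane, all of the same degree. So this part has the form $B(y)U_k$. Subtracting $Z_k[B]$ lowers the degree in $y$, and we conclude by induction.
\end{proof}

\end{document}
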